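# Canonical Labeling of Inhomogeneous Random Graphs: Smoothed Analysis under Edge Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a canonical form of every graph and runs in expected polynomial time on every random graph with independent edges of probability at most $1-\varepsilon$. The probabilities are otherwise arbitrary, may be zero, and are unknown to the algorithm. Equivalently, graph isomorphism has polynomial smoothed complexity when the only noise is the deletion of each edge with probability $\varepsilon$. The rate $\varepsilon$ may be as small as $\exp(-(\ln n)^{\gamma})$ for an absolute constant $\gamma>0$. In general the expected time is polynomial in $n$ and quasipolynomial in $1/\varepsilon$. A bound polynomial in both would put graph isomorphism in P.

**Keywords:** graph isomorphism, canonical labeling, smoothed analysis, percolation

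**MSC classification:** 05C60, 05C80, 68Q87

## 1. Introduction

A canonical form assigns to each graph an isomorphic copy of it, so that isomorphic graphs receive the same copy. Computing one solves the graph isomorphism problem. No polynomial-time algorithm is known for either task. Babai (2016, 2019) solves both in quasipolynomial time, and the best bound we know for isomorphism is $n^{O(\log n/(\log\log n)^{1/6})}$ (Hajiaghayi and JafariRaviz, 2026). Random inputs are easier. Babai, Erdős and Selkow (1980) label almost all graphs in polynomial time, and this is now known for the Erdős–Rényi graph $G(n,p)$ at every density.

Beyond homogeneous models, the strongest result is that of Anastos, Kwan and Moore (2025). They show that any graph becomes easy, with high probability, once every pair of vertices is flipped with probability $100/n$. This noise adds about $50n$ uniformly placed edges to a sparse graph, which destroys a lattice, a bipartite structure or any geographic constraint. Spielman and Teng (2004) raise the same objection to their own model of smoothed analysis and propose *zero-preserving* perturbations, under which zero entries stay zero. For an adjacency matrix this means that edges may be deleted but never created. Is isomorphism easy for a random subgraph of an arbitrary graph? To our knowledge this has been open even when half of the edges are deleted.

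In this paper we show that it is. Suppose the edges of $G$ are independent, each with probability at most $1-\varepsilon$. Theorem 6.1 gives a canonical form of $G$ in expected time
$$
n^{O(1)}\exp\big((\ln(1/\varepsilon))^{O(1)}\big).
$$
This covers bond percolation on every graph. It also covers block models, graphon models and the inhomogeneous random graphs of Bollobás, Janson and Riordan (2007), at any sparsity, provided their link probabilities are capped at $1-\varepsilon$.

The paper makes three contributions. First, we describe the symmetry that can survive edge deletion. Such graphs are far from rigid, but degree statistics confine most of the ambiguity to small classes and small repeated pieces. Second, we turn this description into a canonical form. Finally, we show that the dependence on $1/\varepsilon$ cannot be made polynomial without solving the worst-case problem.

Section 2 explains the approach and reviews earlier work. Section 3 sets up the model and states the published results that we use. Section 4 contains the structure theorem, Section 5 the algorithm, and Section 6 its running time. Section 7 concludes. The structure theorem is proved in the Appendix.

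Throughout, graphs are simple and have vertex set $V$ with $|V|=n$. We write $\deg v$ for the degree in $G$ and $A$ for the adjacency matrix of $G$. All implied constants are absolute.

## 2. Main Idea

### 2.1. Simple Model

Consider a vertex with $k$ children, each of which has $b$ potential leaves of its own. Keep each leaf edge with probability $1-\varepsilon$. The degree of one child takes a prescribed value with probability at most $(\varepsilon b)^{-1/2}$. If $b$ is polylogarithmic, this is far too large for a union bound over pairs of vertices. Indeed, a percolated forest of stars has many identical components.

The multiset of all $k$ degrees, however, takes a prescribed value with probability at most
$$
k!\,(\varepsilon b)^{-k/2}. \tag{2.1}
$$
For fixed $\varepsilon$, $b=k^4$ and $k=\lceil\ln^2 n\rceil$, this is smaller than every power of $1/n$. Ties between degrees are therefore common, but many ties in one place are rare.

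### 2.2. From the Simple Model to Arbitrary Graphs

Two difficulties arise in general. The first is that all degrees may be small, so that no single degree fluctuates much. We then apply (2.1) to sums of degrees. The sets to be summed over come from the automorphism group of a small ball, whose isomorphism type we can afford to compute exactly.

The second is that vertices of large degree may be shared. If two vertices see the same hub, the degree of the hub does not separate them. We therefore follow the *difference* between the walk counts of two tied vertices, in which shared parts cancel. This difference can meet only a few vertices of large degree. It follows that tied vertices of large degree form a sparse auxiliary graph, and each further tie in one of its components costs more probability than there are ways to place it.

### 2.3. Related Literature

The theorem of Babai, Erdős and Selkow (1980) was extended to expected running time by Babai and Kučera (1979). Sparser Erdős–Rényi graphs were treated by Bollobás (1982), Czajka and Pandurangan (2008) and Linial and Mosheiff (2017). The last range of densities was settled by Anastos, Kwan and Moore (2025) and by Verbitsky and Zhukovskii (2025). Isaev et al. (2026) treat random regular graphs, whose edges are dependent.

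Smoothed analysis of graph isomorphism was introduced by Gaudio, Rácz and Sridhar (2022). The work closest to ours is Anastos, Kwan and Moore (2025). Their theorem covers, with high probability, independent edges with all probabilities in $[100/n,\,1-100/n]$. We remove the lower bound entirely and bound the expected time, at the price of a stronger upper bound on the probabilities. For probabilities at most $1/2$ our guarantee contains theirs. Their algorithm is combinatorial, whereas ours uses group theory.

They also explore the vertices that appear differently in walks from two roots, and apply anticoncentration there. Lemma A.3 follows this idea. Their exploration relies on the expansion supplied by the added edges, which is unavailable here. Comparing vertices through the degrees of their neighbors goes back at least to Czajka and Pandurangan (2008).

The other borrowed ideas are the following. Luks (1982) observed that rooted connected graphs of bounded degree have restricted automorphism groups. Processing small color classes one pair at a time is due to Babai (1979) and Furst, Hopcroft and Luks (1980), and canonization through cosets of labelings to Babai and Luks (1983). Charging a slow algorithm to a rare event is the method of Babai and Kučera (1979). Lemma A.7 is a probabilistic relative of the orbit counts of Babai and Pyber (1994).

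## 3. General Model and Tools

### 3.1. Results Used

We use the standard polynomial-time algorithms for permutation groups given by generators (Furst, Hopcroft and Luks, 1980), and two deeper results.

**Fact 1** (Babai, 2016, 2019; see also Helfgott, 2019). *There is a constant $c\ge1$ with the following property. Given generators of $K\le\mathrm{Sym}(d)$ and strings $a,a'$ of length $d$, one can compute, in deterministic time $\exp(O((\ln d)^c))$ times a polynomial in the input length:*

1. *the coset of all elements of $K$ that map $a$ to $a'$;*
2. *a string $\mathrm{CF}_K(a)$ in the $K$-orbit of $a$ that is the same for all strings in this orbit.*

In particular, a canonical labeling and generators of the automorphism group of a colored graph on $d$ vertices can be found within such a bound. To make $\mathrm{CF}_K$ depend only on $K$, we always supply the same generators. For each $i<j$ we take the lexicographically first element of $K$, if there is one, that fixes $1,\dots,i-1$ and maps $i$ to $j$.

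**Fact 2** (Maróti, 2002, Theorem 1.1). *A primitive permutation group $K$ of degree $d$ satisfies one of the following:*

1. *$\mathrm{Alt}(a)^b\le K\le \mathrm{Sym}(a)\wr\mathrm{Sym}(b)$, with $d=\binom al^b$ for some $l$;*
2. *$K$ is one of the Mathieu groups $M_{11},M_{12},M_{23},M_{24}$;*
3. *$|K|\le d^{\,1+\log_2 d}$.*

### 3.2. Random Graph Model

Let $0<\varepsilon\le1/2$ and $q=1-\varepsilon$.

**Assumption 1.** *Conditional on some latent variable, the edges of $G$ are independent and have probabilities $p_{uv}\le q$.*

We can generate $G$ by drawing a graph $H$ with edge probabilities $p_{uv}/q$ and then keeping each edge of $H$ independently with probability $q$. Our bounds are uniform in $H$, so we treat $H$ as fixed and call it the *host*. The algorithm sees only $G$.

We assume that $n$ exceeds an absolute constant, and set
$$
k=\big\lceil \varepsilon^{-1}(\ln n)^{c+1}\big\rceil,\qquad \theta=k^{500},\qquad s=\theta^4,\qquad m=\theta^6,\qquad t=m^{3+\log_2 m}.
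$$
Thus $k$ is large, $\varepsilon\ge1/k$, and $\ln t=O(\ln^2k)$. We have not optimized the exponents. An event is *negligible* if its probability is $\exp(-\Omega(\varepsilon k))$. Since $\varepsilon k\ge(\ln n)^{c+1}$, a union of $n^{O(1)}$ negligible events is negligible.

## 4. Identification of Vertices by Degree Statistics

### 4.1. Views and Classes

A vertex is *low* if its degree in $G$ is at most $\theta$, and *high* otherwise. A *piece* is a component of the subgraph induced on the low vertices. A piece is *large* if it has more than $s$ vertices.

For a low vertex $x$, let $B_j(x)$ be the ball of radius $j$ around $x$ within its piece. If the piece is large, let $r(x)$ be the least $j$ with $|B_j(x)|>s$. The *view* $W(x)$ is the subgraph of $G$ induced on $B_{r(x)-1}(x)$ and all its neighbors. It is rooted at $x$, and each vertex is labeled by its degree in $G$. It has at most $s(\theta+1)\le m$ vertices, and its low vertices are exactly those of $B_{r(x)}(x)$.

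Color each vertex by its degree and, if it lies in a large piece, by the isomorphism type of its view. Then run color refinement: repeatedly split each color according to the multiset of neighboring colors, numbering the new colors lexicographically. The result is an ordered partition of $V$ into *classes* that commutes with isomorphisms. It is equitable, meaning that two vertices of one class have equally many neighbors in each class.

We write $x\sim y$ if $x$ and $y$ lie in the same class. A vertex is *tied* if its class has another member.

### 4.2. Frame and Blocks

A piece is *repeated* if one of its vertices $x$ satisfies $x\sim y$ for some $y$ in another piece. By equitability, every walk from $x$ can be copied from $y$ through the same classes. Hence every vertex of a repeated piece has a classmate in another piece. In other words, a low vertex lies in a repeated piece exactly when its class meets at least two pieces.

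The *frame* $F$ consists of the high vertices that are not tied, together with all pieces that are large or not repeated. It is a union of classes. The components of $G-F$ are the *blocks*. A block consists of tied high vertices and repeated pieces with at most $s$ vertices each. Let $J$ be the largest number of high vertices in a block, with $J=0$ if there are none.

A block can be very large, as the example of a star shows. The next theorem says that it nevertheless has few high vertices.

**Theorem 4.1** (Structure). *For every host $H$ there is an event $\mathcal E$ with negligible complement such that:*

1. *on $\mathcal E$, every class contained in the frame has at most $t$ vertices;*
2. *for $1\le j\le k$, we have $\ \mathbb P(\mathcal E\cap\{J\ge j\})\le n^2k^{-10j}$.*

## 5. Algorithm

A *labeling* is a bijection $\lambda:V\to\{1,\dots,n\}$, and $G^\lambda$ is the relabeled graph. We represent a coset of labelings $K\lambda$, where $K\le\mathrm{Sym}(n)$, by $\lambda$ and generators of $K$. Put $J_0=\lceil(\ln n)^c\rceil$, so that $J_0\le k$. The input is $G$ and the integer $k$.

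**Step 1: Classes.** Canonize the views by Fact 1, and compute the classes, the frame and $J$. If a frame class has more than $t$ vertices, or if $J\ge J_0$, apply Fact 1 to the whole graph and stop. We call this the *fallback*.

**Step 2: Blocks.** Color the vertices of each block $B$ by their classes. For each ordering of the high vertices of $B$, do the following.

- Give each low vertex of $B$ a further color, the set of positions of its high neighbors in $B$.
- Canonize each colored piece by Fact 1.
- Label $B$ by listing the high vertices in the chosen order, and then the canonically labeled pieces in sorted order.

The lexicographically least colored graph obtained in this way is a canonical form of $B$.

We also obtain generators of the color-preserving group $\mathrm{Aut}(B)$. The subgroup fixing all high vertices is generated by automorphisms of the colored pieces and by swaps of isomorphic pieces. Fix one minimizing ordering. Comparing its labeling with that of any other minimizing ordering gives an automorphism of $B$. Every automorphism maps the fixed ordering to a minimizing one, so these elements and the subgroup generate $\mathrm{Aut}(B)$. We discard redundant generators as they appear.

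**Step 3: Initial coset.** Let $\Lambda$ be the set of labelings of the following kind. They list the frame classes in order, arbitrarily within each class. They then list the blocks in sorted order of canonical form, each labeled so as to give that form.

This set is a coset of a product of symmetric groups and wreath products, whose generators are known from Step 2. All its members send a given class to the same set of labels and agree on the labeled copy of $G-F$. They also agree on the edges at a vertex that is not tied, since such a vertex is adjacent to all or none of each class. Every other edge has an end in a low frame class.

**Step 4: Frame.** Go in lexicographic order through the pairs of classes $(C,D)$ such that $C$ is a low frame class and some edge joins $C$ to $D$. Every vertex of $D$ has a neighbor in $C$, so $|C||D|\le t^2\theta$.

Let $K\lambda$ be the current coset. The group $K$ acts on $\lambda(C)\times\lambda(D)$, and adjacency in $G^\lambda$ defines a string $a$ on this set. The canonical form of $a$ under this action does not depend on the choice of $\lambda$ in the coset. Replace $\Lambda$ by the set of its members that produce this canonical string. The new coset is found by Fact 1, followed by taking a preimage under the action.

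**Step 5: Output.** Return $G^\lambda$ for any remaining $\lambda$.

All remaining labelings give the same graph. If $\varphi:G\to G'$ is an isomorphism, both graphs make the same decision in Step 1. Without the fallback, induction shows that the coset for $G'$ equals $\Lambda\varphi^{-1}$ at every stage. The outputs therefore agree. Taking $G'=G$ shows also that $\lambda^{-1}\Lambda=\mathrm{Aut}(G)$ at the end.

Outside the fallback, Fact 1 is applied only to domains of size $t^{O(1)}$. We have thus proved the following.

**Lemma 5.1.** *The algorithm computes a canonical form and the automorphism group of every graph. There is a bound $R=n^{O(1)}\exp(O((\ln k)^{2c}))$ such that its running time is at most $R\cdot J!$ without the fallback, and at most $R+\exp(O((\ln n)^c))$ with it.*

## 6. Expected Running Time

### 6.1. Upper Bound

We split the expectation into three parts. On $\mathcal E\cap\{J<J_0\}$ the fallback is not used. By Theorem 4.1, this event contributes at most
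$$
R\Big(1+\sum_{j=1}^{k}k^j\,n^2k^{-10j}\Big)\le R(1+n^2).
$$

On $\mathcal E\cap\{J\ge J_0\}$ the fallback is used. This event has probability at most $n^2\exp(-10(\ln n)^c\ln k)$. Since $k$ is large, it contributes at most $R+n^2$.

The complement of $\mathcal E$ has probability $\exp(-\Omega((\ln n)^{c+1}))$. The running time never exceeds $R\exp(O((\ln n)^c\ln\ln n))$, so this event contributes $O(R)$.

Finally, $\ln k\le\ln(1/\varepsilon)+O(\ln\ln n)$. This yields our main result.

**Theorem 6.1** (Expected Running Time). *Under Assumption 1, the algorithm computes a canonical form and the automorphism group of $G$ in expected time*
$$
n^{O(1)}\exp\big(O((\ln(1/\varepsilon))^{2c})\big).
$$

The same bound holds for testing $G$ against any graph $G'$, even one chosen after seeing $G$. Compute the classes of both graphs, and reject if the sizes of the frame classes or the values of $J$ differ. Otherwise Lemma 5.1 gives the same time bound for both canonical forms.

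Assumption 1 weakens as $\varepsilon$ decreases. One choice of $\varepsilon$ therefore serves all larger values.

**Corollary 6.2.** *Let $\gamma=1/(2c)$. A single deterministic algorithm, given only the graph, computes a canonical form in expected polynomial time whenever the edges are conditionally independent with probabilities at most $1-\exp(-(\ln n)^\gamma)$. In particular, its average running time over all spanning subgraphs of any graph is polynomial.*

### 6.2. Dependence on the Deletion Rate

Take any graph as the host and let $\varepsilon=n^{-2}$. With probability at least $1/2$ no edge is deleted. The running time of a deterministic algorithm on the host is then at most twice its expected running time. For $\varepsilon=n^{-\delta}$, the same argument applies to a graph on $d$ vertices padded with isolated vertices to $n=\lceil d^{2/\delta}\rceil$. This gives the following.

**Proposition 6.3.** *Fix $0<\delta\le2$. If a deterministic algorithm computes a canonical form in expected polynomial time for every host when $\varepsilon=n^{-\delta}$, then graph isomorphism is in P. In particular, this would follow from a version of Theorem 6.1 that is polynomial in $1/\varepsilon$.*

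## 7. Conclusions

Graph isomorphism is easy on average whenever edges are independent and none is nearly certain. Neither homogeneity nor a sprinkling of new edges is needed. Deleting a vanishing fraction of the edges leaves only small worst-case instances, which can be solved one at a time.

The constants are far too large for practical use. The theorem also does not cover models with edges of probability one, such as hard random geometric graphs. Whether the same conclusion holds under random deletion of vertices, and for samples from every graphon, remains open.

## Appendix: Proof of Theorem 4.1

A vertex is *heavy* if it has more than $\theta$ neighbors in the host, and *light* otherwise. These notions are not random. Every high vertex is heavy, and every light vertex is low.

To *expose* a vertex is to reveal the states of all host edges at it. If the edges to be revealed are chosen using only earlier revelations, the remaining host edges stay independent, each present with probability $q$. We often use the following consequence: an affine function of the unrevealed states with a nonzero coefficient takes any given value with probability at most $q$.

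**Outline of the proof.**

- *Step 1.* Vertices of large pieces lie in classes of size at most $t$ (Section A.1).
- *Step 2.* Tied high vertices have small degree in an auxiliary graph $\Gamma$ (Section A.2).
- *Step 3.* A block with many high vertices forces many equal degrees within two connected subsets of $\Gamma$, which is unlikely (Section A.3).

Two supporting lemmas are proved in Section A.4.

### A.1. Large Pieces

**Lemma A.1.** *Outside a negligible event, any two isomorphic views have a low vertex in common.*

*Proof.* Fix $x\ne y$. Let $E$ be the event that their views exist, are isomorphic, and have no low vertex in common.

Define the *layers* of $y$ as follows. Put $Y_0=\{y\}$, and let $Y_{j+1}$ consist of the vertices outside $Y_0\cup\dots\cup Y_j$ that are adjacent to a low vertex of $Y_j$. The low vertices of $Y_j$ are those at distance $j$ from $y$ in its piece, and $W(y)$ has vertex set $Y_0\cup\dots\cup Y_{r(y)}$. Define the layers of $x$ in the same way. An isomorphism of views preserves layers, by induction, and so forces $r(x)=r(y)$.

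Expose the layers of $x$ in order until $W(x)$ is known. The exposed set $X$ is the vertex set of $W(x)$. Put $r=r(x)$. For $j<r$, let $\mathcal F_j$ be the information obtained by exposing $X\cup Y_0\cup\dots\cup Y_{j-1}$ and revealing the host edges inside $Y_j$.

Given $\mathcal F_j$, the degrees of the vertices of $Y_j$ are independent, and each is a known number plus a binomial variable. Call $v\in Y_j$ *active* if it has an unrevealed host edge. Let $a_j$ be the number of active vertices.

On $E$, each low $w\in Y_{j+1}$ has a low neighbor $v\in Y_j$, and neither lies in $X$. The edge $vw$ is therefore unrevealed in $\mathcal F_j$, so $v$ is active. Each such $v$ has at most $\theta$ neighbors. Hence, on $E$,
$$
a_j\ge1\quad(j<r),\qquad \sum_{j<r}a_j\ge s/\theta=\theta^3 .
$$

Suppose first that $r\ge k$. On $E$, the degree sum of each of $Y_0,\dots,Y_{k-1}$ equals the known sum for the corresponding layer of $x$. When $a_j\ge1$, the $j$th equality has conditional probability at most $q$. This case thus has probability at most $q^k$.

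Suppose now that $r<k$. On $E$, some $j<r$ satisfies $a_j\ge\theta^3/k$ and $|Y_j|\le m$. Fix $j$ and condition on an outcome of $\mathcal F_j$ with these properties. Let $M_y$ be the graph induced on $Y_0\cup\dots\cup Y_j$. Mark each of its vertices by its layer and, outside $Y_j$, by its degree in $G$. Define $M_x$ likewise. Both are known.

If $M_x$ and $M_y$ are not isomorphic, $E$ is impossible. Otherwise fix an isomorphism $\psi:M_y\to M_x$. An isomorphism of the views restricts to $\psi g$ for some $g\in\mathrm{Aut}(M_y)$. So $E$ requires $(\deg v)_{v\in Y_j}$ to lie in the $\mathrm{Aut}(M_y)$-orbit of the known vector $(\deg\psi(v))_{v\in Y_j}$.

List the vertices of $M_y$ layer by layer. Each vertex after $y$ is adjacent to an earlier low vertex. Its orbit under the pointwise stabilizer of all earlier vertices thus has size at most $\theta$. The product of these orbit sizes is $|\mathrm{Aut}(M_y)|$, which therefore has no prime factor above $\theta$.

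Lemma A.7, applied to the group induced on $Y_j$, bounds the conditional probability of $E$ by $q^k$. A union bound over at most $n^3$ triples $(x,y,j)$ finishes the proof. ∎

**Lemma A.2.** *In any graph, the view of a given vertex shares a low vertex with at most $t$ views.*

*Proof.* Fix a low vertex $w$, and let $d(y)$ denote distance from $w$ within its piece. Put
$$
Z_i=\{y:\ d(y)\le2^i,\ |B_{d(y)}(y)|\le m\}.
$$
Then $|Z_0|\le\theta+1\le m$.

Given $y\in Z_{i+1}$, take $y'$ on a shortest path from $y$ to $w$ with $d(y')=\lceil d(y)/2\rceil$. The ball $B_{d(y')}(y')$ contains $y$ and is contained in $B_{d(y)}(y)$. Thus $y'\in Z_i$, and each $y'$ arises from at most $m$ vertices $y$. Hence $|Z_{i+1}|\le m|Z_i|$.

If $w$ lies in $W(y)$, then $|B_{d(y)}(y)|\le m$ and $d(y)<m$. So $w$ lies in at most $|Z_{\lceil\log_2m\rceil}|\le m^{2+\log_2m}$ views. A view has at most $m$ low vertices, and the lemma follows. ∎

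### A.2. Heavy Vertices Near a Tied Pair

Call a function on $V$ *balanced* if it sums to zero over each class. Let $\chi$ be the indicator of the low vertices. If $f$ is balanced, then so is $\chi f$, and by equitability so is $Af$.

For distinct $x,y$, with indicator vectors $e_x,e_y$, define
$$
g_0=e_x-e_y,\qquad g_1=Ag_0,\qquad g_{j+1}=A(\chi g_j)\quad(1\le j<n).
$$
If $x\sim y$, then every $g_j$ and every $Ag_j$ is balanced. For a piece $P$ with adjacency matrix $A_P$, all low neighbors of its vertices lie in $P$, so
$$
g_{j+1}|_P=A_P^{\,j}\,(g_1|_P). \tag{A.1}
$$

Let $U_j$ be the union of the supports of $g_0,\dots,g_j$, with $U_{-1}=\emptyset$. Let $T(x,y)$ be the set of heavy vertices that lie in $U_n$ or have a host neighbor in $U_n$.

**Lemma A.3.** *Outside a negligible event, $|T(x,y)|\le k^2$ for all distinct $x\sim y$.*

*Proof.* Fix $x\ne y$. Let $\mathcal F_j$ be the information obtained by exposing $U_0,\dots,U_{j-1}$ in turn. It determines $g_0,\dots,g_j$.

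Let $N_j$ be the set of vertices outside $U_j$ that have a host neighbor in $U_j$ but none in $U_{j-1}$. All host edges at a vertex of $N_j$ are unrevealed in $\mathcal F_j$. Such a vertex has a host neighbor $v\in U_j\setminus U_{j-1}$, and $g_j(v)\ne0$.

For $i\ge1$, each vertex of $U_i\setminus U_{i-1}$ has a neighbor in $U_{i-1}$. Hence every vertex of $T(x,y)\setminus\{x,y\}$ lies in $N_j$, where $j$ is the first index for which it has a host neighbor in $U_j$. We show that, outside a negligible event, $x\sim y$ implies:

- (a) fewer than $k$ of the sets $N_j$ are nonempty;
- (b) each $N_j$ contains fewer than $k$ heavy vertices.

These give $|T(x,y)|\le(k-1)^2+2\le k^2$.

*Proof of (a).* If $x\sim y$, then $\sum_v g_j(v)\deg v=0$ for every $j$. This sum is determined by $\mathcal F_{j+1}$. If $N_j\neq\emptyset$, an unrevealed edge from $U_j$ to $N_j$ appears in it with a nonzero coefficient. The sum then vanishes with conditional probability at most $q$. So the probability that $x\sim y$ and (a) fails is at most $q^k$.

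*Proof of (b).* Condition on $\mathcal F_j$, and suppose that $N_j$ contains distinct heavy vertices $u_1,\dots,u_k$. Choose host edges $u_iv_i$ with $g_j(v_i)\ne0$, and let $\xi_i\in\{0,1\}$ be their states. The $v_i$ need not be distinct. Let $Q$ be the set of all $u_i$ and $v_i$.

Reveal every host edge except the $u_iv_i$ and those joining some $u_i$ to $V\setminus Q$. The degrees of the $v_i$ now lie in a known set $D$ of at most $k(k+1)$ integers. The numbers $d_i=\deg u_i-\xi_i$ are independent of one another and of $\xi$. Each is a known number plus a binomial variable with at least $\theta-2k$ trials.

Put $I_i=\{d_i,d_i+1\}$. Call $i$ *bad* if $I_i$ meets $D$ or some $I_l$ with $l<i$. By Lemma A.6(a), given $d_1,\dots,d_{i-1}$, this has probability at most
$$
2\big(k(k+1)+2k\big)\big(\varepsilon(\theta-2k)\big)^{-1/2}\le 1/k .
$$
So at least $k/4$ indices are bad with probability at most $2^kk^{-k/4}$, which is negligible.

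Suppose fewer than $k/4$ are bad. The sets $I_i$ of the other indices are pairwise disjoint, and each bad set meets at most two of them. Thus, for at least $k/4$ indices $i$, the set $I_i$ avoids $D$ and every other $I_l$.

Now reveal everything except $\xi$. For such an index $i$, the set $V_i=\{v:\deg v\in I_i\}$ does not depend on $\xi$, and $V_i\cap Q=\{u_i\}$. Therefore
$$
\sum_{v\in V_i}(Ag_j)(v)=\text{a known number}+g_j(v_i)\,\xi_i .
$$
The set $V_i$ is a union of classes, so $x\sim y$ forces this sum to vanish. This prescribes at least $k/4$ of the $\xi_i$, which has probability at most $q^{k/4}$. A union bound over $x$, $y$ and $j\le n$ finishes the proof. ∎

Call a piece *narrow* if at most $k^2$ high vertices have a host neighbor in it. When the conclusion of Lemma A.3 holds, we have two consequences.

- **(C1)** A tied vertex has at most $k^2$ heavy host neighbors.
- **(C2)** Every repeated piece is narrow.

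The first holds because $x\in U_n$. For the second, take $x\sim y$ with $x\in P$ and $y$ in another piece. By (A.1), $g_j|_P=A_P^{\,j}e_x$, which is positive at distance $j$ from $x$. So $P\subseteq U_n$.

Let $\Gamma$ be the graph on the high vertices in which two vertices are adjacent if they are adjacent in the host, or have host neighbors in a common narrow piece. It is determined by $H$, the set of low vertices, and the graph that $G$ induces on them.

**Lemma A.4.** *Outside a negligible event, every tied high vertex has fewer than $k^7$ neighbors in $\Gamma$.*

*Proof.* Fix distinct heavy vertices $x,y$, where $x$ has at most $k^2$ heavy host neighbors. By Lemma A.3 and (C1), it suffices to show that the following event is negligible: $x$ is high, has at least $k^7$ neighbors in $\Gamma$, and $|T(x,y)|\le k^2$.

Reveal all host edges except those joining $x$ to light vertices. Light vertices are always low, and the degrees of all other heavy vertices are now known. So we know what the pieces and $\Gamma$ will be if $x$ is high. We work with these known objects, and assume that $x$ has at least $k^7$ neighbors in $\Gamma$.

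Discard the $\Gamma$-neighbors of $x$ that are host neighbors of $x$. Discard also those having a host neighbor in a narrow piece that contains a heavy host neighbor of $x$. At most $k^2+k^4$ vertices are discarded.

Choose a remaining neighbor $u_1$ and a narrow piece $P_1$ that joins it to $x$ in $\Gamma$. Discard the at most $k^2$ high vertices with a host neighbor in $P_1$, and repeat. We obtain distinct high vertices $u_i$ and distinct pieces $P_i$ for $1\le i\le k^4$. Each $P_i$ contains a light host neighbor $z_i$ of $x$ and a host neighbor $w_i$ of $u_i$.

Let $\ell_i$ be the distance from $z_i$ to $w_i$ in $P_i$, and put
$$
Z_i=\big(A_{P_i}^{\,\ell_i}(g_1|_{P_i})\big)(w_i).
$$
Since $g_1(v)=A_{vx}-A_{vy}$, the variable $Z_i$ is an affine function of the unrevealed edges from $x$ into $P_i$. The edge $xz_i$ has a positive coefficient. So the $Z_i$ are independent, and each is nonzero with probability at least $\varepsilon$.

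As $\varepsilon k^4\ge k^3$, Chernoff's bound shows that more than $k^2$ of them are nonzero, except with probability at most $\exp(-k^3/8)$. If $x$ is high, then $Z_i=g_{\ell_i+1}(w_i)$ by (A.1). Thus $Z_i\ne0$ implies $u_i\in T(x,y)$, and so $|T(x,y)|>k^2$. ∎

### A.3. High Vertices in a Block

For a heavy vertex $u$, let $b_u$ be its number of light neighbors in $H$, and $X_u$ its number of light neighbors in $G$. Call $u$ *typical* if $X_u\le qb_u+b_u^{2/3}$.

Let $\mathcal E$ be the event that the conclusions of Lemmas A.1, A.3 and A.4 hold, and that every heavy $u$ with $b_u\ge\theta/2$ is typical. By Hoeffding's inequality, the last condition fails with probability at most $n\exp(-2(\theta/2)^{1/3})$. So the complement of $\mathcal E$ is negligible.

Let $\Gamma^*$ be the subgraph of $\Gamma$ induced on the vertices $u$ that have $b_u\ge\theta/2$ and fewer than $k^7$ neighbors in $\Gamma$. On $\mathcal E$ it contains every tied high vertex, by (C1) and Lemma A.4.

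**Lemma A.5.** *Suppose that $\mathcal E$ holds and $J\ge j\ge1$. Then $\Gamma^*$ has connected vertex sets $S,S'$, each of size at most $j$, with the following property. In any listing of $S\cup S'$, at least $j/4$ vertices have the same degree in $G$ as an earlier vertex.*

*Proof.* Some block contains a subtree with exactly $j$ high vertices. Let $S$ be their set, and root the tree. We construct a random class-preserving homomorphism $\varphi$ from the tree to $G$. Map the root to a uniform member of its class. For a child $v$ of $u$, let $\varphi(v)$ be a uniform neighbor of $\varphi(u)$ in the class of $v$.

By equitability, each $\varphi(v)$ is uniform on the class of $v$. All vertices of $S$ are tied, so each is moved with probability at least $1/2$. Fix a $\varphi$ that moves at least $j/2$ of them, and put $S'=\varphi(S)$.

Consider a path in the tree between two high vertices, with only low interior vertices. It is either a single edge, or its interior lies in one repeated piece. The same holds for its image under $\varphi$, because being high and lying in a repeated piece are properties of classes. By (C2), the two ends are equal or adjacent in $\Gamma$, both for the path and for its image. Hence $S$ and $S'$ are connected in $\Gamma^*$.

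At least $j/2$ vertices of $S\cup S'$ share their degree with another vertex of this set. A group of $g\ge2$ equal degrees contains $g-1\ge g/2$ repetitions, which proves the lemma. ∎

**Proof of Theorem 4.1.** On $\mathcal E$, Lemmas A.1 and A.2 show that a class meeting a large piece has at most $t$ vertices. Any other frame class is a single vertex, or lies within one piece of size at most $s\le t$. This proves part 1.

For part 2, condition on all host edges whose ends are both heavy or both light. Each remaining edge has exactly one heavy end, and whether a heavy vertex $u$ is high depends only on $X_u$. Condition further on the set of high vertices and on all edges at the heavy vertices that are low.

The graph $\Gamma^*$ is now known. The variables $X_u$ of the high vertices are independent, and each is binomial conditioned to be at least a known threshold. Moreover, $\deg u-X_u$ is known.

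A connected set of size at most $j$ in $\Gamma^*$ is the range of a walk of $2j$ steps that is allowed to stand still. There are thus at most $nk^{14j}$ such sets, and at most $n^2k^{28j}$ pairs $(S,S')$.

Fix a pair and list $S\cup S'$. By Lemma A.6(b), given the earlier degrees, a vertex is typical and repeats one of them with probability at most $2jk^{-160}\le k^{-158}$. So at least $j/4$ vertices do so with probability at most $4^jk^{-39j}$. Lemma A.5 now gives
$$
\mathbb P(\mathcal E\cap\{J\ge j\})\le n^2k^{28j}\,4^jk^{-39j}\le n^2k^{-10j}. \qquad ∎
$$

### A.4. Supporting Lemmas

**Lemma A.6.** *Let $X$ be binomial with $b\ge1$ trials and success probability $q$.*

*(a) For every $x$, $\ \mathbb P(X=x)\le(\varepsilon b)^{-1/2}$.*

*(b) If $b\ge\theta/2$ and $a\le x\le qb+b^{2/3}$, then $\mathbb P(X=x\mid X\ge a)\le k^{-160}$.*

*Proof.* (a) For $|\tau|\le\pi$,
$$
|\varepsilon+qe^{i\tau}|^2=1-4q\varepsilon\sin^2(\tau/2)\le\exp(-2\varepsilon\tau^2/\pi^2).
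$$
Fourier inversion gives $\mathbb P(X=x)\le\frac1{2\pi}\int_{\mathbb R} e^{-b\varepsilon\tau^2/\pi^2}\,d\tau\le(\varepsilon b)^{-1/2}$.

(b) We may assume $x\ge0$. For $0\le i\le qb+2b^{2/3}$,
$$
\frac{\mathbb P(X=i+1)}{\mathbb P(X=i)}=\frac{(b-i)q}{(i+1)\varepsilon}\ge\frac{1-2b^{-1/3}/\varepsilon}{1+3b^{-1/3}/q}\ge1-\frac5{\varepsilon b^{1/3}} .
$$
Let $w=\lfloor\varepsilon b^{1/3}/10\rfloor$. Each of the values $x,\dots,x+w$ then has probability at least $\mathbb P(X=x)/2$. So the conditional probability is at most $2/(w+1)\le20/(\varepsilon b^{1/3})\le k^{-160}$. ∎

**Lemma A.7** (Anticoncentration of Orbits). *Let $K$ be a permutation group on a set $\Omega$ with $|\Omega|\le m$, and suppose that $|K|$ has no prime factor above $\theta$. Let $Z=(Z_v)_{v\in\Omega}$ have independent coordinates, each a constant plus a binomial variable with success probability $q$. Call $v$ active if its binomial variable has at least one trial. If at least $\theta^3/k$ points are active, then $\mathbb P(Z\in O)\le q^k$ for every orbit $O$ of $K$ on $\mathbb Z^\Omega$.*

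*Proof.* Write $Z(C)=\sum_{v\in C}Z_v$. The event $Z\in O$ prescribes $Z(\Delta)$ for each orbit $\Delta$ of $K$ on $\Omega$. If at least $k$ orbits contain an active point, the bound follows.

Otherwise some orbit $\Delta$ has at least $\theta^3/k^2$ active points. Choose a maximal chain of $K$-invariant partitions $\Pi_0,\dots,\Pi_h$ of $\Delta$, running from $\{\Delta\}$ to the singletons. Each step at least halves the cell size, so $h\le\log_2m\le k$. The *children* of a cell of $\Pi_i$ are the cells of $\Pi_{i+1}$ inside it. Call a cell *rich* if it has at least $k^4$ active points.

*Case 1: some $\Pi_i$ has at least $k$ rich cells.* The event $Z\in O$ prescribes the multiset $\{Z(C):C\in\Pi_i\}$. Choose $k$ rich cells and condition on the sums of all other cells. At most $k!$ vectors of values remain possible for the chosen sums. By Lemma A.6(a), the probability is at most
$$
k!\,(\varepsilon k^4)^{-k/2}\le k^{-k/2}\le q^k .
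$$

*Case 2: every $\Pi_i$ has fewer than $k$ rich cells.* The cell $\Delta$ is rich and singletons are not. So there are at most $k^2$ rich cells in all, and each active point of $\Delta$ lies in a child of a rich cell that is not itself rich. Hence some rich cell $C$ has at least $\theta^3/k^8$ children containing an active point.

Let $K_C$ be the group that the stabilizer of $C$ induces on its children. It is primitive, because the chain is maximal. Its degree is at most $m$, and its order has no prime factor above $\theta$. In the first alternative of Fact 2, Bertrand's postulate gives $a<2\theta$, and also $b\le\log_2m$. In all three alternatives, therefore, $\ln|K_C|=O(\theta\ln^2\theta)\le\theta^2$.

An element of $K$ sends $C$ to one of at most $m$ cells. For each image, it acts on the children of $C$ in one of at most $|K_C|$ ways. So the vector of sums over the children of $C$ takes at most $m|K_C|$ values on $O$. These sums are independent, and at least $\theta^3/k^8$ of them are nonconstant. Thus
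$$
\mathbb P(Z\in O)\le m\,e^{\theta^2}q^{\theta^3/k^8}\le\theta^6\exp\big(\theta^2-\theta^3/k^9\big)\le2^{-k}\le q^k. \qquad ∎
$$
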